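# The localization length of the one-dimensional block Anderson model, without loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yin showed that the bulk localization length of the block Anderson model on a ring equals $\ell_*=\min\{N,\max\{W,W^2g^2\}\}$ up to factors $W^{\pm\tau}$. We remove both factors. The ratio of the localization length to $\ell_*$ is tight in $(0,\infty)$, with explicit tails, uniformly in the coupling and the volume. We also prove bounds of optimal order on inverse participation ratios. For $Wg^2\ge(\log W)^8$ we find the smallest Lyapunov exponent with its leading constant.

## 1. Introduction

### 1.1 The model

Let $V_a$, $a\in\mathbb Z_L$, be independent $W\times W$ GUE matrices with entry variance $1/W$. Let $A_L$ be the adjacency matrix of the cycle and put $N=WL$. For $g\ge0$ set
$$\alpha=\min\{1,g\},\qquad \gamma=\max\{1,g\}^{-2},\qquad H=\alpha A_L\otimes I_W+\sqrt\gamma\,\operatorname{diag}(V_a).$$
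Let $m=m(z)\in\mathbb C_+$ solve
$$m=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{dp}{2\alpha\cos p-z-\gamma m}.$$
It is the Stieltjes transform of an even probability measure with distribution function $F_g$. Fix $\kappa\in(0,1/2)$ and let $J=\{E:F_g(-|E|)\ge\kappa\}$.

The *localization length* $\ell(\psi)$ of a unit vector is the number of coordinates in the shortest cyclic interval carrying at least half of its mass. Put
$$\xi=\max\{1,Wg^2\},\qquad \ell_*=W\min\{L,\xi\},\qquad \mathbf A[F]=\frac1N\,\mathbb E\sum_{\lambda\in J}F(\psi).$$
The sum runs over the normalized eigenpairs $(\lambda,\psi)$ of $H$, and events are identified with their indicators.

### 1.2 Previous results

Fyodorov and Mirlin [FM] predicted the scale $W^2$ for band matrices. For the present model, Peled, Schenker, Shamis and Sodin [PSSS] proved localization for $g\le cW^{-1/2}$. Truong, Yang and Yin [TYY], building on Yau and Yin [YY], proved the lower bound at polynomially small coupling, up to small powers of $W$.

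The best known result is due to Yin [Y, Theorem 1.4]. For fixed $\tau,D>0$, uniformly in $g$ and $L$, all but an expected fraction $W^{-D}$ of the bulk eigenvectors satisfy
$$W^{-\tau}\ell_*\le\ell(\psi)\le W^\tau\ell_*. \tag{1.1}$$
The loss in the upper bound is only logarithmic when $g\le cW^{-1/2}$, $g\asymp1$ or $g\ge W^{c}$ [Y, Theorems 3.1, 3.3, 3.4].

Ghosal and Remy [GR] obtained lossless eigenvector estimates for a different model, with Gaussian hopping blocks, at fixed coupling and $L=O(W)$. Drogin [D] bounded the gaps between Lyapunov exponents below by $c/W$ for GOE blocks and $g=1$. Formulas for the smallest exponent are known for strips of fixed width at weak disorder [SB], and for a continuum multichannel model [Gr].

### 1.3 New results

Throughout, $c,C>0$ depend only on $\kappa$, and $W\ge W_0(\kappa)$.

**Theorem 1.** For all $g\ge0$, $L\ge3$ and $t\ge1$,
$$\mathbf A[\ell>t\ell_*]\le Ce^{-ct},\qquad \mathbf A[\ell<\ell_*/t]\le Ce^{-c\sqrt t}+Ce^{-c(\log W)^2}.$$

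Taking $t=W^\tau$ recovers (1.1). Taking $t$ constant shows that $\ell\asymp\ell_*$ outside an arbitrarily small fraction of the bulk eigenvectors. If $L\le W^B$, Markov's inequality shows that with probability $1-W^{-D}$ every bulk eigenvector satisfies
$$c_{B,D}\,\ell_*(\log W)^{-2}\le\ell\le C_{B,D}\,\ell_*\log W.$$

**Theorem 2.** Let $g>0$ and $L\ge C\max\{1,g^2\}$. For every $E\in J$, every coordinate $x$ and every $t\ge1$,
$$\mathbb P\big(\Im (H-E-i/\ell_*)^{-1}_{xx}>t\big)\le Ce^{-c\sqrt t}+Ce^{-c(\log W)^2}.$$
For every $p>1$ we have $\mathbf A\big[\sum_x|\psi(x)|^{2p}\big]\le C_p\,\ell_*^{1-p}$.

By Theorem 1, the order $\ell_*^{1-p}$ is optimal.

Let $\Lambda_W(E)$ be the smallest nonnegative Lyapunov exponent of the transfer matrices
$$T_a=\begin{pmatrix}(E-\sqrt\gamma V_a)/\alpha&-I\\ I&0\end{pmatrix}.$$
Define $\theta\in(0,\pi)$ by $E+\gamma m(E)=2\alpha\cos(\theta-iq)$ with $q>0$.

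**Theorem 3.** If $Wg^2\ge(\log W)^8$, then uniformly for $E\in J$,
$$\Lambda_W(E)=\frac{1}{8Wg^2\sin^2\theta}\Big(1+O\Big(\frac{(\log W)^3}{\alpha\sqrt W}\Big)\Big).$$

This has the form of Thouless's weak-disorder formula, but it does not require weak disorder. For instance $\Lambda_W(0)\sim1/(8Wg^2)$ throughout the stated range.

### 1.4 Method

We replace every potential by the absorbing scalar $-\gamma m$ and then switch the true potentials on one block at a time. Resolvent entries are then nearly martingales, with relative quadratic variation of order $1/\xi$ per block. The inequality (4.3) damps the error terms, so no loop hierarchy is needed. A separate argument closes the ring at the scale of one level spacing.

Several ingredients are borrowed.

- Resolvent flows along characteristics are used in [vSW, YY].
- Growing a wire slice by slice is the idea of Dorokhov and of Mello, Pereyra and Kumar; see [B].
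- Averaging over cells of $g^2$ blocks and the smoothing step (6.1) follow [Y].
- The last step of §4.3 combines Gaussian integration by parts along a vector field, as in [D, Y], with a logarithmic cutoff of Mermin–Wagner type.

We do not use (1.1).

## 2. Preliminaries

Assume $g>0$. Write $\omega=\log W$, $\nu=W\alpha^2$, $\langle X\rangle=W^{-1}\operatorname{Tr}X$ and $|X|^2=X^*X$. Let $P_U$ be the projection onto a set $U$ of blocks. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $Ce^{-c\omega^2}$. The spectral parameter is always
$$z=E+iy,\qquad E\in J,\qquad 0\le y\le\gamma/W.$$

Let $B_a$ be independent Hermitian Brownian motions with $B_a(1)=\sqrt\gamma V_a$. Thus
$$dB\,X\,dB=\gamma\langle X\rangle dt,\qquad \operatorname{Tr}(X\,dB)\operatorname{Tr}(X'dB)=\gamma\langle XX'\rangle dt.$$
For a continuous complex martingale started at $0$ write $[M]=[M,\bar M]$. If $[M]\le q^2$, then $\mathbb P(\sup|M|>r)\le4e^{-r^2/4q^2}$.

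### 2.1 Three quoted facts

**(Y1)** We have $J\subset[-4,4]$ and $c\le\Im m(z)\le|m(z)|\le C$. For bounded $g$ this is [Y, Lemmas 1.2, A.2]. For large $g$, the set $J$ stays away from $\pm2$ by [Y, Lemma 1.2], and the claim follows from $|\gamma m|\le1/g$.

**(Y2)** [Y, Lemma 7.2] Let $g\ge C$, $n=O(g^2)$, $\Re z'\in J$, $0\le\Im z'\le1$ and $n\Im z'=O(1)$. At energy $z'$, the variable $\max_{j\le n}\|(T_j\cdots T_1)^{\pm1}\|$ has bounded moments of each fixed order, for large $W$.

**(Y3)** [Y, Lemmas 2.1, 2.4] For all $g\ge0$ and $L\ge 3$, $\mathbf A[\ell<cW\min\{L,1/\gamma\}]\le Ce^{-cW}$.

### 2.2 The effective medium

Put $w=z+\gamma m$, and define $\rho$ by $\alpha(\rho+\rho^{-1})=w$ and $|\rho|<1$. Then
$$(\alpha A_{\mathbb Z}-w)^{-1}_{bc}=m\rho^{|b-c|},\qquad 1/m=\alpha(\rho-\rho^{-1}).$$
Let $\eta_0=\Im(\alpha/\rho)$ and $\eta_*=-\alpha\Im\rho=|\rho|^2\eta_0$. We have $\eta_0-\eta_*=\Im w$, $\eta_0+\eta_*=\Im(-1/m)$ and $\eta_0\le\alpha/|\rho|\le|w|+1$. By (Y1),
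$$\eta_0\asymp1,\qquad|\rho|\asymp\alpha,\qquad\eta_*\asymp\alpha^2,\qquad1-|\rho|^2\asymp\gamma. \tag{2.1}$$

A small constant $\epsilon=\epsilon(\kappa)$ is fixed in Steps 1–3 of the proof of Proposition 11. Those steps are deterministic and have constants independent of $\epsilon$. Elsewhere constants may depend on $\epsilon$. Set
$$k=2\ \text{ if } g\le\epsilon,\qquad k=\lceil C_1\gamma^{-1}\log(1/\epsilon)\rceil\ \text{ if } g>\epsilon.$$
By (2.1), we can choose $C_1$ so that $|\rho|^{k-1}\le C\epsilon$ in both cases.

The letter $\Theta$ denotes a random variable with bounded moments that depends only on the potentials in the interval at hand. It may change from line to line.

**(T)** Consider $n\le k$ consecutive blocks. Suppose that $(H-z')f$ vanishes on the interior ones, where $\Re z'=E$ and $|\Im z'|\le\min\{1,C/n\}$. Then the sums $\|f_b\|^2+\|f_{b+1}\|^2$ within the interval agree up to a factor $\Theta$. This remains true if one diagonal block is changed by $O(1)$.

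For $k=2$ there is nothing to prove. For $\epsilon<g\le C$ only boundedly many transfer matrices are involved. For $g\ge C$ it is (Y2).

### 2.3 Two resolvent lemmas

Let $\mathcal H$ be invertible with $D=-\Im\mathcal H\ge0$. Ward's identity states that $\Im x^*\mathcal H^{-1}x=f^*Df$, both for $f=\mathcal H^{-1}x$ and for $f=(\mathcal H^*)^{-1}x$.

**Lemma 4.** Let $\mathcal H,\mathcal H'$ be two such matrices. Put $h=\Im x^*\mathcal H^{-1}x$, $h'=\Im x^*\mathcal H'^{-1}x$, $f=\mathcal H^{-1}x$ and $f'=(\mathcal H'^*)^{-1}x$. If $|f'^*(\mathcal H'-\mathcal H)f|^2\le Ahh'$, then $h$ and $h'$ agree up to a factor $A+2$.

*Proof.* The resolvent identity gives $(h-h')^2\le Ahh'$. ∎

**Lemma 5.** Suppose $\mathcal H-\zeta P_U$ is invertible for $\Im\zeta\ge0$, and let $0\le D_0\le D$. Put $f=(\mathcal H-\zeta P_U)^{-1}x$ and $q(\zeta)=\Im x^*f-f^*D_0f$.

(a) The average of $q$ under the centered Cauchy law of width $d$ is at most $q(id)$.

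(b) If $\mathcal H$ is $\sqrt\gamma\operatorname{diag}(V_a)_{a\in U}$ plus a deterministic matrix, then $\mathbb Eq(0)\le C\,\mathbb Eq(id)$ for $d=W^{-1}\sqrt{\gamma/|U|}$.

*Proof.* The function $q$ is nonnegative and superharmonic in the upper half-plane, which gives (a). The component of the potential along $P_U$ is an $N(0,d^2)$ variable independent of the other components. Its density is at most $C$ times its convolution with the Cauchy density of width $d$. So (b) follows from (a). ∎

## 3. A flow down to the level spacing

We treat two situations together. In the first, $U=\{1,\dots,k\}$, $U_*=\{k-1,k\}$ and $s_1=k-1$. In the second, $\gamma=1$, $U=U_*$ is a single block and $s_1=1$. Write $P_*=P_{U_*}$.

Each block has a clock $t_b(s)$ that increases from $0$ to $1$ at unit speed. It runs during $[b-1,b]$ if $b\notin U_*$, and during $[s_1-1,s_1]$ if $b\in U_*$.

Let $\mathcal H$ be deterministic with $\Im\mathcal H\le0$. If $|U|>2$, assume that its rows and columns indexed by $U$ are those of $\alpha A_L\otimes I_W-z$. Given $K>0$ and scalars $\mu_b$ with $|\mu_b-m|\le\frac12\Im m$, put
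$$R(s)=\Big[\mathcal H-i\frac KWP_*+\sum_{b\in U}\big(B_b(t_b)-\gamma(1-t_b)\mu_b\big)P_b\Big]^{-1}.$$
The inverse exists in all our applications. Define $U_s=U_*\cup\{b:t_b(s)<1\}$ and
$$\delta_b=\langle R_{bb}\rangle-\mu_b,\qquad Q_{bc}=\langle R_{bc}R_{cb}\rangle,\qquad\Delta_s=\max_{b\in U_s}|\delta_b|,$$
$$\hat\eta_s=K/W+\gamma(s_1-s),\qquad\Psi_s=(W\hat\eta_s)^{-1/2}.$$
The matrix $Q$ is symmetric, so its Hermitian part is its entrywise real part.

**Lemma 6.** Suppose that $\Delta_0\le\omega^{-2}$ and that $\gamma\Re Q(0)\le1-c$ as a quadratic form. There is a constant $K_0$ such that for $K_0\le K\le W$ there is a stopping time $\tau\le s_1$ with $\mathbb P(\tau<s_1)\le Ce^{-cK}$ and the following properties.

(a) For $s\le\tau$,
$$\Delta_s\le C(\Delta_0+\Psi_s),\qquad\int_0^s\gamma\max_{b,c\in U_r}|Q_{bc}(r)|\,dr\le C.$$
Moreover $\|\Delta_s\mathbf 1_{s\le\tau}\|_{L^p}\le C(\Delta_0+\sqrt p\,\Psi_s^2)$ for $p\ge2$.

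(b) Let $x$ vanish on the interior blocks of $U$, and let $h_s=\Im x^*R(s)x>0$. Up to time $\tau$, $dh/h$ has drift $O(\gamma\Delta/\hat\eta)\,ds$ and quadratic variation $O(\gamma/(W\hat\eta^2))\,ds$. In particular $\mathbb P(h_{s_1}>Ch_0)\le Ce^{-cK}$.

*Proof.* **Deterministic bounds.** For any $v$, and $f=Rv$ or $f=R^*v$, we claim that
$$\max_{b\in U_s}\|f_b\|^2\le C\hat\eta_s^{-1}\Im v^*Rv+C\Big(\sum_{b\text{ interior to }U_s}\|v_b\|\Big)^2. \tag{3.1}$$
For $s\ge s_1-1$ this is Ward's identity.

Before that time $k>2$, so $\alpha>\epsilon$. On the interior of $U_s$, the vector $f$ solves a recurrence with scalar, time-independent coefficients. The corresponding $2\times2$ transfer products are bounded. Indeed, the transfer matrix at energy $w$ has eigenvalues $\rho^{\pm1}$, with $|\rho|^{-k}\le C$ and $|\rho-\rho^{-1}|\ge c$, and the perturbations have total size $O(1)$.

So any consecutive pair $\|f_c\|^2+\|f_{c+1}\|^2$ in $U_s$ controls the left side of (3.1), up to the source term. Give weight $K/W$ to the pair $U_*$ and weight $\gamma$ to each pair whose clocks have not started. The total weight is at least $c\hat\eta_s$, and Ward's identity gives (3.1).

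Taking $v$ in a single block, we find for $b,c\in U_s$, as long as $\Delta_s\le1$,
$$\|R_{bc}\|\le C/\hat\eta,\qquad\langle|R_{bc}|^2\rangle\le C/\hat\eta. \tag{3.2}$$
The same recurrence, applied in both indices, gives
$$R_{bc}=\sum_{i,j\in U_*}c_{bi}c_{cj}R_{ij}+d_{bc}I\qquad(b,c\in U_s), \tag{3.3}$$
with bounded scalars $c_{bi},d_{bc}$ that do not depend on time.

**Evolution.** Let $a$ run over the one or two blocks whose clocks are running. Itô's formula gives $dR=\sum_a(-R\,dB_a\,R+\gamma\delta_aRP_aR\,ds)$. By (3.2), up to martingale terms,
$$d\delta_b=\gamma\sum_aQ_{ba}\delta_a\,ds,\qquad dQ_{bc}=\gamma\sum_aQ_{ba}Q_{ac}\,ds+O(\gamma\Delta/\hat\eta^2)\,ds.$$

Let $M^{(1)}$ and $M^{(2)}$ collect the martingale parts of $\langle R_{ij}\rangle$ and of $\langle R_{ij}R_{i'j'}\rangle$, with all indices in $U_*$. There are at most twenty of these. By (3.3) they control the omitted martingales. By (3.2),
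$$[M^{(1)}]_s\le C\Psi_s^4,\qquad[M^{(2)}]_s\le C\Psi_s^4/\hat\eta_s^2.$$

Let $\mathbf t=\operatorname{diag}(t_b)$. The solution of $\dot{\bar Q}=\gamma\bar Q\dot{\mathbf t}\bar Q$ with $\bar Q(0)=Q(0)$ is
$$\bar Q=Q(0)+\gamma Q(0)\sqrt{\mathbf t}\,\big(1-\gamma\sqrt{\mathbf t}\,Q(0)\sqrt{\mathbf t}\big)^{-1}\sqrt{\mathbf t}\,Q(0).$$
The inverse is bounded by hypothesis and $\gamma|U|\le C$, so $\bar Q$ has bounded entries. Put $\Xi_s=\max_{b,c\in U_s}|Q_{bc}-\bar Q_{bc}|$.

Let $\tau$ be the first time, capped at $s_1$, at which one of the following holds:
$$\Delta\ge1,\qquad\int\gamma\Xi\ge1,\qquad|M^{(1)}|\ge\Psi,\qquad|M^{(2)}|\ge\Psi/\hat\eta.$$
Up to time $\tau$,
$$\Delta_s\le\Delta_0+C|M^{(1)}_s|+C\int_0^s\gamma(1+\Xi)\Delta,$$
$$\Xi_s\le C|M^{(2)}_s|+C\int_0^s\gamma\big((1+\Xi)\Xi+\Delta/\hat\eta^2\big).$$
Gronwall's inequality gives $\Delta_s\le C(\Delta_0+\sup_{r\le s}|M^{(1)}_r|)$, and then $\Xi_s\le C(\Delta_0+\Psi_s)/\hat\eta_s$.

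Thus $\Delta$ and $\int\gamma\Xi$ are $O(\omega^{-1}+K^{-1/2})$, and the first two conditions never trigger if $K_0$ is large. Splitting into dyadic ranges of $\hat\eta$, the last two trigger with probability at most $C\sum_{j\ge0}e^{-c2^jK}$. The $L^p$ bound follows from the bound on $[M^{(1)}]$. This proves (a). Part (b) follows from the equation for $dR$, from (3.1) and from (a). ∎

## 4. The open chain

### 4.1 The process

Fix a $W\times W$ matrix $\Sigma$ with $\Im\Sigma\le0$. Write $s=n+t$ with $n$ an integer and $0\le t<1$. Let $\mathcal G(s)$ be the inverse of the following block Jacobi matrix on $\{1,\dots,n+1\}$:

- the hopping is $\alpha$;
- the diagonal blocks are $B_a(1)-z$ for $a\le n$, and $B_{n+1}(t)+t\gamma m-\alpha/\rho$ for $a=n+1$;
- the matrix $\Sigma$ is added to the first diagonal block.

The last block has absorption $\eta_s=\eta_0-t\gamma\Im m$, which decreases to $\eta_-=\eta_*+y>0$ as $t\uparrow1$. A null vector would vanish on the last block and hence everywhere, so the inverse exists.

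Let $G_s=\mathcal G(s)_{n+1,n+1}$. For $v\in\mathbb C^W$ let $u_s=\mathcal G(s)_{n+1,1}v$, and define $\Phi_s$ by $u_s=\Phi_su_0$. Eliminating the first $n$ blocks restarts the process from
$$\Sigma_n=-\alpha^2(\Sigma_{n-1}+B_n(1)-z)^{-1},\qquad \Sigma_0=\Sigma.$$
So $\Phi$ is a cocycle over the Markov chain of *states* $\Sigma_n$. By the Schur formula, the existing entries of $\mathcal G$ are continuous at integer times, and
$$G_n-m=\rho^2(G_{n-}-m),\qquad u_n=\rho\,u_{n-}. \tag{4.1}$$
The choice $\Sigma=\alpha\rho$ gives $G_0=m$.

Put $\delta=\langle G\rangle-m$. Between integer times,
$$dG=-G\,dB\,G+\gamma\delta G^2ds,\qquad du=-G\,dB\,u+\gamma\delta Gu\,ds. \tag{4.2}$$
By Ward's identity $\eta G^*G\le\Im G$, so $S=1+2i\eta G$ is a contraction. Define
$$\phi=\eta\|u\|^2,\qquad\hat u=u/\|u\|,\qquad\sigma=\hat u^*S\hat u,\qquad\mathcal T=\operatorname{Tr}(1-S^*S),$$
$$\beta=\gamma\Big(\langle G^2\rangle-\frac{\Im m}\eta\Big),\qquad d\vartheta=\frac{\gamma\,ds}{2W\eta^2}.$$
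Over one block, $\vartheta$ increases by $\gamma/(2W\eta_0\eta_-)$.

Since $\Re\langle G^2\rangle=\langle G^*G\rangle-2\langle(\Im G)^2\rangle$, we have the damping inequality
$$\Re\langle G^2\rangle\le\frac{\Im\langle G\rangle}\eta-2(\Im\langle G\rangle)^2,\qquad\text{so}\qquad \Re\beta\le\frac{\gamma|\delta|}\eta-2\gamma(\Im\langle G\rangle)^2. \tag{4.3}$$

Between integer times the following three equations hold:
$$d(\eta\delta)=\beta\,\eta\delta\,ds+dM^\delta,\qquad d[M^\delta]\le\frac{\gamma\Im\langle G\rangle}{W^2\eta}\,ds, \tag{4.4}$$
$$\frac{d\phi}\phi=\Big(2W\eta\Im(\delta\sigma)-\frac{\mathcal T}2\Big)d\vartheta+dM^\phi,\qquad d[M^\phi]=\big(\|S^*\hat u\|^2-\Re\sigma^2\big)d\vartheta, \tag{4.5}$$
$$d\sigma=\beta\sigma\,ds+O(1+W\eta|\delta|+\mathcal T)\,d\vartheta+dM^\sigma,\qquad d[M^\sigma]\le C\,d\vartheta. \tag{4.6}$$

Equation (4.4) follows by taking the trace in (4.2). For the other two we use
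$$\hat u^*G\hat u=\frac{\sigma-1}{2i\eta},\qquad\langle G^*G\rangle=\frac{\Im\langle G\rangle}\eta-\frac{\mathcal T}{4W\eta^2},\qquad G^*S=G-\frac i{2\eta}(1-S^*S).$$
The drift of $\|u\|^2$, divided by $\gamma\|u\|^2$, is $\langle G^*G\rangle+2\Re(\delta\,\hat u^*G\hat u)$. Also $dM^\phi=-2\Re(\hat u^*G\,dB\,\hat u)$, whose quadratic variation is
$$2\gamma W^{-1}\big(\|G^*\hat u\|^2+\Re(\hat u^*G\hat u)^2\big)ds.$$
This gives (4.5). The drift of $u^*Su$, divided by $\gamma\|u\|^2$, is
$$\langle G^*SG\rangle+\Big(\langle G^*G\rangle+\langle G^2\rangle-\frac{\Im m}\eta\Big)(\sigma-1)+O\Big(\frac{|\delta|}\eta\Big)=\langle G^2\rangle\sigma+O\Big(\frac{|\delta|}\eta+\frac{\mathcal T}{W\eta^2}\Big).$$
Both $u^*Su$ and $\|u\|^2$ have quadratic variation at most $C\|u\|^4d\vartheta$. The quotient rule gives (4.6).

At integer times, (4.1) shows that $\phi$ and $\eta\delta$ are multiplied by numbers of modulus $\eta_*/\eta_-\le1$. It also gives
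$$S_n=(\rho/\bar\rho)(S_{n-}-2iyG_{n-}). \tag{4.7}$$

Finally, $1-\|S^*\hat u\|^2\le\mathcal T$. With the exponential martingale $\mathcal M=\exp(M^\phi/2-[M^\phi]/8)$, equation (4.5) therefore gives
$$\sqrt{\phi_s/\phi_0}\le\mathcal M_s\exp\int_0^s\Big(-\frac{1+\mathcal T}8+(1+W\eta|\delta|)\,|\sigma|\Big)d\vartheta. \tag{4.8}$$

We distinguish **Case I**, $\nu\ge\omega^8$, from **Case II**, $\nu<\omega^8$. Put $\delta_*=\omega^2/W$ in Case I and $\delta_*=W^{-1/2}$ in Case II. Call a state *regular* if $|\delta|\le\delta_*$. Let $n_1=\lceil\xi\omega^2\rceil$.

**Proposition 7.**

(a) If $G_0=m$, then w.o.p. $|\delta_n|\le\delta_*/2$ for all integers $n\le2n_1$.

(b) Start from a regular state. For a unit vector $x$ in block $1$ and $1\le n\le\xi$,
$$\mathbb P(\Im x^*\mathcal G(n)x>C)\le Ce^{-c\xi/n}+Ce^{-c\omega^2}.$$

(c) Start from a regular state. For a unit vector $u$ and $n\le2n_1$, there is an event $\Omega$ that holds w.o.p. such that $\mathbb E[\|\Phi_nu\|;\Omega]\le2e^{-cn/\xi}$.

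### 4.2 Proof in Case I

Here $\xi=\nu/\gamma$ and $\eta_-\asymp\alpha^2$, so $\vartheta_n\asymp n/\xi$. Divide $[0,2n_1]$ into *cells* of length $\lceil1/\gamma\rceil$. There are $O(W\omega^2)$ of them. On each cell $\int d\vartheta\le C/\nu$ and $\int\gamma\eta^{-1}ds\le C\omega$. Stop the process when $W\eta|\delta|$ reaches $\omega^3$.

**Lemma 8.** Suppose that $dY=\beta Y\,ds+dM+dA$ until this or an earlier stopping time, where $A$ has finite variation and $[M]$ increases by at most $q^2$ on each cell. At integer times $Y$ may also be multiplied by numbers of modulus at most $1$. Then w.o.p., until the stopping time,
$$|Y_s|\le Ce^{-c\gamma s}|Y_0|+C\omega q+C\int_0^se^{-c\gamma(s-r)}|dA_r|.$$

*Proof.* Before stopping, $|\delta|\le C\omega^3/\nu=o(1)$. So (4.3) gives $\Re\beta\,ds\le2\omega^3d\vartheta-c\gamma\,ds$. For $Z=(|Y|^2+q^2)^{1/2}$, Itô's formula gives
$$dZ\le Z(2\omega^3d\vartheta-c\gamma\,ds)+c\gamma q\,ds+d[M]/q+|dA|+dM',\qquad d[M']\le d[M].$$
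The integrating factor is deterministic. It is at most $Ce^{-c\gamma(s-r)}$, because $\omega^3/\nu=o(1)$. W.o.p. the stochastic integral within each cell stays $O(\omega q)$. Summing the geometric series over the cells proves the lemma. ∎

**(a)** Apply Lemma 8 to (4.4) with $q=C\sqrt\omega/W$. W.o.p.,
$$W\eta|\delta|\le CW|\delta_0|+C\omega^{3/2}\le C\omega^2. \tag{4.9}$$
So from a regular state, w.o.p. the process is not stopped. Taking $\delta_0=0$ gives (a).

**(b)** Let $h=\Im x^*\mathcal Gx$, so that $h_0\le1/\eta_0$. Stop also when $h$ reaches $1+1/\eta_0$. Let $u$ and $\tilde u$ be the last blocks of $\mathcal Gx$ and $\mathcal G^*x$, and put $Y=\eta\,\tilde u^*u$.

By Ward's identity, $\eta\|u\|^2\le h$ and $\eta\|\tilde u\|^2\le h$. Itô's formula then gives
$$dY=\beta Y\,ds+O(W\eta|\delta|)\,d\vartheta+dM,\qquad d(x^*\mathcal Gx)=2W\eta\delta\,Y\,d\vartheta+dM',$$
with $d[M],d[M']\le C\,d\vartheta$. At integer times $Y$ is multiplied by $\rho^2\eta_0/\eta_-$.

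By Lemma 8 and (4.9), w.o.p. $|Y_s|\le Ce^{-c\gamma s}+C\omega\nu^{-1/2}$. The total drift of $h$ up to time $n\le\xi$ is then $O(\omega^3\nu^{-1/2})=o(1)$. Since $[M']_n\le Cn/\xi$, part (b) follows.

**(c)** Apply Lemma 8 to (4.6). The additional jumps in (4.7) have size at most $2y/\eta_-\le C/\xi$. W.o.p.,
$$|\sigma_s|\le Ce^{-c\gamma s}+C\omega\nu^{-1/2}+C\int_0^se^{-c\gamma(s-r)}\mathcal T_r\,d\vartheta_r. \tag{4.10}$$
Let $\Omega$ be the event where (4.9) and (4.10) hold. On $\Omega$,
$$\int_0^n(1+W\eta|\delta|)|\sigma|\,d\vartheta\le C\omega^3\nu^{-1/2}\Big(1+\int_0^n(1+\mathcal T)\,d\vartheta\Big).$$
By (4.8), $\|\Phi_nu\|\le2\mathcal M_ne^{-\vartheta_n/10}$ on $\Omega$. Taking expectations proves (c). ∎

### 4.3 Proof in Case II

Now $\gamma=1$. Put $K_1=W\eta_-$, so that $c\nu\le K_1\le C\xi\le C\omega^8$.

Start from a regular state and consider one block. For $K\ge K_1$, run the same process with the absorption increased by $(K-K_1)/W$, keeping $\Sigma$ and $v$. Equations (4.3)–(4.6) and (4.8) still hold, with the increased $\eta$. Let $G^{(K)}$ and $\phi^{(K)}$ be the values at time $1-$.

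If $\max\{K_0,K_1\}\le K\le W\omega^{-3}$, then Lemma 6 applies with a single block and $\mu=m$. Indeed $\Delta_0\le W^{-1/2}+CK/W$, and the stability hypothesis follows from (4.3) and $\eta_0\ge\Im m$.

For $K'\ge K$, the resolvent identity gives
$$G^{(K)}=XG^{(K')}\ \text{ with }\ \|X\|\le K'/K,\qquad\text{so}\qquad\phi^{(K)}\le(K'/K)\,\phi^{(K')}. \tag{4.11}$$

**(a)** Take $K=\max\{K_1,\omega^2\}$. W.o.p. $|\langle G^{(K)}\rangle|\le C$. By the resolvent identity, (4.11) and Ward's identity,
$$|\langle G_{1-}-G^{(K)}\rangle|\le\frac KW\cdot\frac K{K_1}\langle|G^{(K)}|^2\rangle\le\frac{CK}{K_1}.$$
Since $|\rho|^2\le CK_1/W$, equation (4.1) gives $|\delta_1|\le C\omega^8/W$. Iterating proves (a), and does so from any regular state.

**(b)** We may assume that $\nu$ is large, since otherwise the bound is trivial. Apply Lemma 6 with $K=K_1$ on each block. Stop at the first irregular state or the first block on which $\tau<1$. This happens before time $n\le\nu$ with probability at most $C\nu e^{-c\nu}+Ce^{-c\omega^2}$.

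Let $h=\Im x^*\mathcal Gx$. By Lemma 6 and Minkowski's inequality, the total drift of the stopped $dh/h$ has $L^p$ norm at most $C\sqrt p\,n/\nu$. Its quadratic variation is at most $Cn/\nu$. Since $h_0\le C$, part (b) follows.

**(c)** Let $\Omega$ be the event that all states up to time $n$ are regular. It suffices to prove that from a regular state with $\phi_0=1$,
$$\mathbb E\sqrt{\phi_{1-}}\le1-c/\xi. \tag{4.12}$$

*Step 1: $\mathbb E\phi^{(K)}\le C$ for $\max\{K_0,K_1\}\le K\le C\omega^8$.* By (4.5) and Lemma 6(a), we have $\mathbb P(\phi^{(K')}>C)\le Ce^{-cK'}$ for $K\le K'\le\sqrt W$. Combine this with (4.11) and the crude bound $\phi^{(K)}\le CW(1+\|V_1\|)^2$.

*Step 2: there is a constant $K_2\ge K_0$ such that $\mathbb E\sqrt{\phi^{(K)}}\le1-c/K$ for $\max\{K_1,K_2\}\le K\le C\omega^8$.* Up to time $\tau$, Lemma 6(a) gives
$$W\eta|\delta|\le C\sqrt{W\eta},\qquad\Big|\exp\int_0^s\beta\Big|\asymp\eta_s.$$
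Solving (4.6) by variation of constants, we get for $s\le\tau$
$$|\sigma_s|\le\tilde\sigma_s+C\int_0^s\mathcal T\,d\vartheta,\qquad0\le\tilde\sigma_s\le1,\qquad\|\tilde\sigma_s\|_{L^4}\le C(\eta_s+\Psi_s).$$

We have $\int_0^\tau(1+W\eta|\delta|)\,d\vartheta\le CK^{-1/2}$. So for large $K$ the $\mathcal T$ term in this bound is absorbed by the one in (4.8). On $\{\tau=1\}$ the exponent in (4.8) is then at most $-c/K+Z$, where
$$Z=\int_0^\tau(1+W\eta|\delta|)\,\tilde\sigma\,d\vartheta\le1.$$
By the $L^4$ bound in Lemma 6(a),
$$\|Z\|_{L^2}\le C\int_0^1(1+\sqrt W\eta)(\eta+\Psi)\,d\vartheta\le CK^{-3/2}.$$
The initial value of $\phi$ in the shifted process is $1+O(K/W)$, and $\mathbb E\mathcal M_1^2\le C$. Using Step 1 on $\{\tau<1\}$, we obtain
$$\mathbb E\sqrt{\phi^{(K)}}\le e^{-c/K}(1+CK^{-3/2})+Ce^{-cK}.$$
This proves Step 2, and also (4.12) when $K_1\ge K_2$.

*Step 3: $K_1<K_2$.* Put $\mathcal H=G_{1-}^{-1}$, and for real $a$ let
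$$F_a=\sqrt{\eta_-}\,\|(\mathcal H-a/W)^{-1}v\|.$$
Then $F_0=\sqrt{\phi_{1-}}$. Apply Lemma 5(a) with $D_0=-\Im\Sigma$, then Jensen's inequality, then Step 2 with $K=2K_2$. This shows that the average of $\mathbb EF_a$ under a Cauchy law of width $2K_2-K_1$ is at most $1-c$.

Hence $\mathbb EF_a\le1-c'$ for some $|a|\le C$. It remains to show that
$$\partial_a\mathbb EF_a=o(1)\quad\text{uniformly for }|a|\le C. \tag{4.13}$$
Replacing $\Sigma$ by $\Sigma-a/W$ changes $\delta_0$ and $\phi_0$ by $O(1/W)$, which affects none of the estimates above. So we may take $a=0$.

Write $F=F_0$, $G=\mathcal H^{-1}$ and $u=Gv$. Lemma 5(b), (4.11) and Step 1 give $\mathbb EF^2\le C$. Lemmas 5(b), 4 and 6 give
$$\mathbb E\,\eta_-\|G\|^2\le\mathbb E\operatorname{Tr}\Im G\le C\omega^2\,\mathbb E\operatorname{Tr}\Im G^{(\omega^2)}\le CW\omega^2.$$

Let $\chi(s)=\chi_0(\omega^{-1}\log(1/|s|))$. Here $\chi_0$ is a fixed smooth function with values in $[0,1]$, equal to $0$ below $1/8$ and to $1$ above $1/4$. Put $X=\chi(|\mathcal H|)$. Writing $\partial_Y$ for the derivative in $V_1$ in the direction $Y$, we have
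$$-\partial_aF=W^{-1}(\partial_{1-X}F+\partial_XF).$$

Since $\mathcal H(u-u_0)=-(V_1+m)u_0$, we have $\|(1-X)u\|\le CW^{1/4}(1+\|V_1\|)$. Therefore
$$W^{-1}\mathbb E|\partial_{1-X}F|\le W^{-1}\mathbb E\big[\sqrt{\eta_-}\,\|G\|\,\|(1-X)u\|\big]\le C\omega W^{-1/4}.$$

For the other term we integrate by parts. The Gaussian divergence of a vector field $Y(V_1)$ has second moment at most $W\mathbb E\|Y\|_{\rm HS}^2+\mathbb E\|\nabla Y\|_{\rm HS}^2$.

The matrix $X$ is a diagonal block of $\chi$ applied to the Hermitian matrix $\begin{pmatrix}0&\mathcal H\\\mathcal H^*&0\end{pmatrix}$. The derivative of this matrix function multiplies entries, in an eigenbasis, by the divided differences $\chi[\cdot,\cdot]$. If $s_i$ are the singular values of $\mathcal H$, it follows that
$$|W^{-1}\mathbb E\,\partial_XF|^2\le C\,\mathbb E\Big[\frac1W\sum_i\chi(s_i)^2+\frac1{W^2}\sum_{i,j}\chi[s_i,s_j]^2\Big]. \tag{4.14}$$

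By Lemma 6, w.o.p. for all dyadic $r\in[W^{-1/4},2W^{-1/20}]$,
$$\#\{i:s_i\le r\}\le4r^2\|G^{(Wr)}\|_{\rm HS}^2\le4Wr\,\Im\langle G^{(Wr)}\rangle\le CWr.$$
On this event the first term in (4.14) is $O(W^{-1/8})$. For $s\le s'$, with $\hat s=\max\{s,W^{-1/4}\}$ and $\hat s'$ defined likewise,
$$|\chi[s,s']|\le\frac{C(1+\log(\hat s'/\hat s))}{\omega\,\hat s'},$$
and $\chi[s,s']=0$ if $s\ge W^{-1/8}$. So pairs with $s'\ge W^{-1/20}$ contribute $O(W^{-1/40})$. A dyadic decomposition bounds the remaining pairs by
$$C\omega^{-2}\sum_{0\le j'\le j\le C\omega}2^{j'-j}(1+j-j')^2\le C/\omega.$$
Off the event, the bracket in (4.14) is at most $CW^{1/2}$. This proves (4.13) and completes the proof of Proposition 7. ∎

### 4.4 Chains of arbitrary length

**Lemma 9.** For every state $\Sigma$ and every integer $n\ge0$, $\mathbb E\|\Phi_n\|^2\le CW^2$.

*Proof.* Let $n\ge1$, $\|u_0\|=1$ and $v=G_0^{-1}u_0$. Apply Lemma 5(b) to $\mathcal H=\mathcal G(n)^{-1}$, with $D_0=-\Im\Sigma$ on block $1$ and $U$ the first $\min\{n,k\}$ blocks. Then $\mathbb E\phi_n\le C\mathbb Eq$, where
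$$q=f^*D'f,\qquad f=(\mathcal H-idP_U)^{-1}v,\qquad D'=D+dP_U-D_0.$$

We claim that $\|f_1\|^2+\|f_2\|^2\le W\Theta q$.

- If $n\ge k$, this follows from (T) and $dk\asymp1/W$.
- If $n=1$ and $k=2$, it is immediate.
- Otherwise it follows from (T), $f_{n+1}=\rho f_n$ and $q\ge\eta_0\|f_{n+1}\|^2$.

Place $u_0$ in block $1$. Then $x=(\mathcal H-idP_U)(f-u_0)$ is supported on blocks $1$ and $2$. It does not involve $\Sigma$, and $\|x\|\le C(1+\|V_1\|)$. Ward's identity gives
$$q\le2\Im x^*(f-u_0)+C\le\Theta\big(1+\sqrt{Wq}\big).$$
Thus $q\le W\Theta$. Summing over an orthonormal basis of vectors $u_0$ proves the lemma. ∎

For a finite interval $I$ of blocks, let $\mathcal G^I$ be the inverse of $H_I-z$ with $\alpha\rho$ added to the diagonal block at each end. It is the restriction of $\mathcal G(|I|)$ for the process started from $G_0=m$. Call $I$ *good* if
$$|\rho|^2\,|\langle\mathcal G^I_{ii}\rangle-m|\le W^{-1/2}\quad\text{at both end blocks }i.$$

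**Corollary 10.** Let $x$ be a unit vector in a block of $I$ at distances $n_\pm$ from the two ends. Put $h^I_x=\Im x^*\mathcal G^Ix$. The following hold uniformly in $|I|$.

(a) W.o.p. $I$ is good.

(b) $\mathbb P(h_x^I>C)\le Ce^{-c\xi/(n_++1)}+Ce^{-c\omega^2}$.

(c) $h^I_x=\phi_++\phi_-+y\|\mathcal G^Ix\|^2$, where $\phi_\pm\ge0$, $\mathbb E\phi_\pm\le CW^2$ and $\mathbb E\sqrt{\phi_\pm}\le Ce^{-cn_\pm/\xi}$.

*Proof.* Suppose the initial state is regular w.o.p. Then Proposition 7(c) and Lemma 9 give
$$\mathbb E\|\Phi_nu\|\le Ce^{-cn/\xi}\qquad(n\le2n_1,\ \|u\|=1). \tag{4.15}$$
In particular $\mathbb E\|\Phi_{n_1}\|\le Ce^{-c\omega^2}$.

Now run an arbitrary state and the state with $G_0'=m$ using the same noise. The resolvent identity gives
$$G_n-G_n'=\Phi_n(G_0-m)\tilde\Phi_n,\qquad \tilde\Phi_n=m^{-1}\mathcal G'(n)_{1,n+1}.$$
The matrix $\tilde\Phi_n$ has the law of the transpose of $\Phi'_n$. By Lemma 9 and (4.15), w.o.p. $\|G_{n_1}-G'_{n_1}\|\le W^{-2}$.

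By Proposition 7(a), every initial state therefore leads w.o.p. to a regular state at time $n_1$. By the Markov property, the process started from $m$ is regular w.o.p. at each fixed integer time. Together with reflection symmetry this gives (a). Restarting at the block of $x$ and using Proposition 7(b) gives (b).

Splitting at time $n_1$ and using Lemma 9 and Cauchy–Schwarz, we also get
$$\sup_\Sigma\mathbb E\|\Phi_{2n_1}\|\le e^{-c\omega^2}. \tag{4.16}$$
Iterating (4.16) extends (4.15) to all $n$.

The decomposition in (c) is Ward's identity. The term $\phi_+$ is the value of $\phi$ at time $n_++1$ for the process restarted at the block of $x$, with $\|u_0\|=\|G_0x\|\le C$. The term $\phi_-$ is its mirror image. This proves (c). ∎

## 5. Closing the ring

Let $L\ge4k$ and $y>0$. Let $U=\{1,\dots,k\}$ be the *gap*, and let $I$ be its complement, with end blocks $\partial=\{0,k+1\}$. Write $\mathbb P_U$ and $\mathbb E_U$ for averages over the potentials in $U$. Put
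$$G^H=(H-z)^{-1},\qquad h_x^K=\Im x^*(H-z-iKP_*/W)^{-1}x.$$
Here $x$ is a unit vector either in a block of $I$ or in block $k$. Set $\bar h_x=h_x^I$ in the first case and $\bar h_x=1$ in the second.

**Proposition 11.**

(a) If $I$ is good, then $\mathbb P_U(h_x^1>Cr\bar h_x)\le Ce^{-cr}$ for $1\le r\le\omega^2$.

(b) We always have $\mathbb E_U\Im x^*G^Hx\le CW\bar h_x$. If $I$ is good, then $\mathbb E_U\Im x^*G^Hx\le C\bar h_x$.

*Proof.* In Steps 1–4 assume that $I$ is good.

**Step 1: the gap filled with effective medium.** Let $R^0$ be the resolvent of the ring with the potentials in $U$ replaced by $-\gamma m$. The solutions of the free recurrence on $U$ with unit boundary data are
$$p^0_b=\frac{\rho^b-\rho^{2k+2-b}}{1-\rho^{2k+2}},\qquad p_b^{k+1}=p^0_{k+1-b}.$$
They satisfy $|p^i_b|\le C|\rho|^{|b-i|}$.

Eliminating $U$ adds the $2\times2$ matrix with diagonal entries $\alpha p_1^0$ and off-diagonal entries $\alpha p_k^0$ on $\partial$. Hence
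$$R^0|_I=\big((\mathcal G^I)^{-1}+\mathcal E\big)^{-1},\qquad \mathcal E=P_\partial\mathcal EP_\partial,\qquad\|\mathcal E\|\le C\epsilon\eta_*.$$
Since $-\Im(\mathcal G^I)^{-1}\ge\eta_*P_\partial$, we have $\|\mathcal G^I_{ij}\|\le1/\eta_*$ and $R^0_{ij}=\mathcal G^I_{ij}+O(\epsilon/\eta_*)$ for $i,j\in\partial$.

For $b,c\in U$, subtracting the Schur formulas for $R^0$ and for the free line gives
$$R^0_{bc}-m\rho^{|b-c|}=\sum_{i,j\in\partial}p_b^ip_c^j\big(R^0_{ij}-m\rho^{|i-j|}\big).$$
Use goodness when $i=j$, and $|\rho|^{k-1}\le C\epsilon$ when $i\ne j$. Since $\eta_*\asymp|\rho|^2$, we obtain
$$\|R^0_{bc}\|\le C,\qquad\langle R^0_{bc}\rangle=m\rho^{|b-c|}+O(\epsilon|\rho|^{-|b-c|}). \tag{5.1}$$
For $x$ in $I$, Lemma 4 and Ward's identity on $I$ give
$$\Im x^*R^0x\le Ch_x^I,\qquad\max_{b\in U}\|(R^0x)_b\|^2\le C|\rho|^2\|P_\partial R^0x\|^2\le C\Im x^*R^0x. \tag{5.2}$$

**Step 2: stability.** Write $R^0=X+iY$ with $X,Y$ Hermitian, and let $Q^0_{bc}=\langle R^0_{bc}R^0_{cb}\rangle$. Then
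$$\Re Q^0_{bc}=\langle|X_{bc}|^2\rangle-\langle|Y_{bc}|^2\rangle.$$
The second matrix is positive semidefinite because $Y\ge0$. The norm of the first is at most its largest row sum. By Ward's identity and (5.1),
$$\gamma\sum_{c\in U}\big(\langle|X_{bc}|^2\rangle+\langle|Y_{bc}|^2\rangle\big)\le\frac{\Im\langle R^0_{bb}\rangle}{\Im m}\le1+C\epsilon.$$

We claim that $\gamma\sum_{c\in U}|\langle Y_{bc}\rangle|^2$ is bounded below by a positive constant independent of $\epsilon$. For $g\le1$ the diagonal term suffices. For $g>1$, use (5.1) on the $\lceil1/\gamma\rceil+1$ consecutive blocks starting at $b$ in one direction. For $j\le\lceil1/\gamma\rceil$, (2.1) gives $|\Im(m\rho^j)|+|\Im(m\rho^{j+1})|\ge c$, which proves the claim.

Hence $\gamma\Re Q^0\le1-c$ for small $\epsilon$.

**Step 3: recentering.** Let $K_0\le K\le\omega^2$ and $\mu_b=m+\zeta_b$. Put
$$R^\mu=\big((R^0)^{-1}-\gamma\operatorname{diag}(\zeta_b)-iKP_*/W\big)^{-1}.$$
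By (5.1) and a Neumann series, the equations $\langle R^\mu_{bb}\rangle=\mu_b$ for $b\in U$ take the form
$$(1-\gamma Q^0)\zeta=O\big(\epsilon+(\gamma k\|\zeta\|_\infty)^2\big),$$
with a right side that is continuous in $\zeta$. The identity
$$(1-\gamma Q^0)^{-1}=1+\gamma Q^0+\gamma^2Q^0(1-\gamma Q^0)^{-1}Q^0$$
and Step 2 bound the $\ell^\infty$ operator norm of this inverse by $C(\gamma k)^2\le C\log^2(1/\epsilon)$.

For small $\epsilon$, Brouwer's theorem gives a solution with $\|\zeta\|_\infty\le\epsilon^{2/3}$. Passing from $R^0$ to $R^\mu$ changes $\gamma Q^0$ by $O((\gamma k)^2\epsilon^{2/3})$ in norm, so the bound of Step 2 persists. This fixes $\epsilon$.

**Step 4: proof of (a).** We have $\Im x^*R^\mu x\le C\bar h_x$. For $x$ in $I$ this follows from (5.2) and Lemma 4. For $x$ in block $k$ it follows from $\|R^\mu_{kk}\|\le C$.

Lemma 6 applies with $R(0)=R^\mu$ and $\Delta_0=0$. It gives $\mathbb P_U(h_x^K>C\bar h_x)\le Ce^{-cK}$. Lemma 4 gives $h_x^1\le(K+2)h^K_x$. Taking $K=\max\{r,K_0\}$ proves (a).

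**Step 5: proof of (b).** We first show that $h_x^1\le W\Theta\bar h_x$ for every $I$. For $x$ in block $k$ this is trivial.

Otherwise, extend $f=\mathcal G^Ix$ by zero and put $f'=(H-\bar z+iP_*/W)^{-1}x$. Comparing the two equations gives
$$|h_x^I-h_x^1|\le\alpha\|f_0\|\,\|f_1'-\bar\rho f'_0\|+\alpha\|f_{k+1}\|\,\|f'_k-\bar\rho f'_{k+1}\|.$$
Here $\alpha^2\|P_\partial f\|^2\le Ch^I_x$. By $|\rho|\le C\alpha$, the equations for $f'$ at blocks $1$ and $k$, and (T), the squares of the remaining factors are at most $\Theta\|P_*f'\|^2\le W\Theta h_x^1$. Thus $h_x^1\le W\Theta h_x^I$.

So $(\mathbb E_U(h_x^1)^2)^{1/2}$ is always at most $CW\bar h_x$. By (a), it is at most $C\bar h_x$ when $I$ is good.

Let $h=\Im x^*(H-z-idP_U)^{-1}x$ with $d=W^{-1}\sqrt{\gamma/k}\asymp1/(kW)$. Lemma 5(b) gives $\mathbb E_U\Im x^*G^Hx\le C\mathbb E_Uh$. Compare $h$ with $h_x^1$ by Lemma 4. By (T), the quantities $d\|P_Uf\|^2$ and $W^{-1}\|P_*f\|^2$ agree up to $\Theta$ for each of the two vectors in that lemma. Hence $h\le\Theta h_x^1$, and Cauchy–Schwarz proves (b). ∎

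## 6. Proofs of the theorems

### Proof of Theorem 2

Let $L\ge4k$, $n_*=\min\{L,\xi\}$ and $y=1/\ell_*\le\gamma/W$. Put $X=\Im G^H_{xx}$. We claim that
$$\mathbb P(X>Cr^2)\le Ce^{-cr}\qquad(2\le r\le\omega^2).$$

If $r\ge\xi$, choose the gap so that $x$ lies in its last block. Lemma 4 gives $X\le(n_*+2)h_x^1$. The claim follows from Corollary 10(a) and Proposition 11(a).

If $r<\xi$, let $x$ lie in block $0$ and put $n=\lceil n_*/r\rceil\le2\xi/r$. Consider the $n$ gaps $\{j+1,\dots,j+k\}$, $0\le j<n$. For each of them, Corollary 10(a),(b) and Proposition 11(a) give
$$\mathbb P(h_x^1>Cr)\le Ce^{-cr}.$$

The projections $P_*$ of these gaps sum to at most $2$, and $\|G^Hx\|^2=\ell_*X$. So at least half of the gaps satisfy
$$W^{-1}\|P_*G^Hx\|^2\le4(n_*/n)X\le4rX.$$
For these gaps Lemma 4 gives $X\le(4r+2)h_x^1$. Thus $X>C'r^2$ forces $h_x^1>Cr$ for half of the gaps. Markov's inequality proves the claim, and with it the tail bound.

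Apply (T) to $k$ blocks starting at the block of $x$. This gives $|G^H_{xx}|^2\le\Theta\|G^Hx\|^2/k$, so $X\le\Theta\ell_*/k\le W^2\Theta$. Together with the tail bound this yields
$$\mathbb EX^p\le C_p,\qquad\mathbb E[X;X>t]\le Ce^{-c\sqrt t}+Ce^{-c\omega^2}.$$

If $|E-\lambda|\le y$, then $X(E)\ge\ell_*|\psi(x)|^2/2$. By (Y1) we have $|J|\ge c$. So for $\lambda\in J$, the kernel $y/((E-\lambda)^2+y^2)$ has integral at least $\pi/4$ over $J\cap[\lambda-y,\lambda+y]$. Hence, for every nondecreasing $F\ge0$,
$$\sum_{\lambda\in J}|\psi(x)|^2F\big(\ell_*|\psi(x)|^2/2\big)\le C\int_JX\,F(X)\,dE. \tag{6.1}$$
Taking $F(s)=s^{p-1}$, taking expectations and averaging over $x$ finishes the proof. ∎

### Proof of Theorem 1

**Lower tail.** If $g=0$ or $L<4k$, then $\ell_*\le CW\min\{L,1/\gamma\}$ and (Y3) applies.

Otherwise, suppose $\ell(\psi)<\ell_*/t$. The coordinates with $|\psi(x)|^2>t/(4\ell_*)$ then carry mass at least $1/4$. Apply (6.1) with $F=\mathbf 1_{(t/8,\infty)}$ and use the bound on $\mathbb E[X;X>t/8]$.

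**Upper tail.** For $g=0$ we have $\ell\le W=\ell_*$. So assume $g>0$. We may also assume that $t$ is large and that $L>t\xi\ge4k$, since $\ell\le N$ and $k\le C\xi$.

We first show that blocks $a,b$ at distance $n\ge2k$ satisfy
$$\mathbb E\sum_{\lambda\in J}\|\psi_a\|\|\psi_b\|\le CWe^{-cn/\xi}. \tag{6.2}$$
For every small $y>0$, Cauchy–Schwarz bounds the sum by
$$CW\int_J\big(\Im\langle G^H_{aa}\rangle\,\Im\langle G^H_{bb}\rangle\big)^{1/2}dE.$$
Choose the gap so that $b$ is its last block. By Proposition 11(b) and Cauchy–Schwarz, the $\mathbb E_U$-expectation of the integrand is at most
$$C\big(1+W\mathbf 1_{I\text{ not good}}\big)\big(\Im\langle\mathcal G^I_{aa}\rangle\big)^{1/2}.$$

For a matrix $Z\ge0$ and a uniform unit vector $x$, we have $\mathbb E(x^*Zx)^2\le2\langle Z\rangle^2$. By Hölder's inequality, $\langle Z\rangle^{1/2}\le C\,\mathbb E(x^*Zx)^{1/2}$. We may therefore replace $\Im\langle\mathcal G^I_{aa}\rangle$ by $h_x^I$ and average over $x$.

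Now use Corollary 10(a),(c), with $n_\pm\ge n-k$. It gives
$$\mathbb E\big[(1+W\mathbf 1_{I\text{ not good}})\sqrt{\phi_\pm}\big]\le Ce^{-cn/\xi}+CW\min\{e^{-cn/\xi},We^{-c\omega^2}\}\le Ce^{-c'n/\xi}.$$

Finally let $y\downarrow0$ with $W,g,L$ fixed. The term $y\|\mathcal G^Ix\|^2$ tends to zero pointwise, because $\mathcal G^I$ has a finite limit. Its expectation is at most $CW/\sqrt\gamma$, by Lemma 5(b) applied to block $a$. So its square root tends to zero in $L^1$. This proves (6.2).

Put $R=\lfloor(t\xi-1)/2\rfloor$. With $|a-b|$ the cyclic distance, define
$$S_1=\sum_{|a-b|>R}\|\psi_a\|\|\psi_b\|,\qquad S_2=\sum_a\|\psi_a\|^4.$$
By (6.2), $\mathbf A[S_1]\le C\xi e^{-ct}$. By Theorem 2 with $p=2$, $\mathbf A[S_2]\le CW/\ell_*=C/\xi$.

If $\ell(\psi)>t\ell_*$, then every ball of radius $R$ has mass less than $1/2$. By Hölder's inequality,
$$\frac12\le\sum_{|a-b|>R}\|\psi_a\|^2\|\psi_b\|^2\le(S_1S_2)^{2/3}.$$
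Hence
$$\mathbf A[\ell>t\ell_*]\le C\,\mathbf A\big[\sqrt{S_1S_2}\big]\le C\sqrt{\mathbf A[S_1]\,\mathbf A[S_2]}\le Ce^{-ct/2}.\qquad∎$$

### Proof of Theorem 3

We are in Case I. Take $y=0$ and $\Sigma=0$. All states are then Hermitian, so $S$ is unitary and $\mathcal T=0$. Also $\phi$ has no jumps. By (4.5),
$$d\log\phi=dM^\phi+\Big(-\frac12+\frac12\Re\sigma^2+2W\eta\Im(\delta\sigma)\Big)d\vartheta.$$

For $n\ge2n_1$, the state at time $n-n_1$ is regular w.o.p. By (4.9) and (4.10), w.o.p. we have $W\eta|\delta|\le C\omega^2$ and $|\sigma|\le C\omega\nu^{-1/2}$ on $[n,n+1]$. The bracket above is always $O(W)$.

Since $\rho=|\rho|e^{-i\theta}$, we have $\eta_0\eta_*=\alpha^2\sin^2\theta$. So $\vartheta$ increases by $1/(2Wg^2\sin^2\theta)$ per block. For a unit vector $u$ it follows that
$$\mathbb E\log\frac{\|\Phi_{n+1}u\|}{\|\Phi_nu\|}=-\frac{1+O(\omega^3\nu^{-1/2})}{8Wg^2\sin^2\theta}\qquad(n\ge2n_1).$$
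The law of $\Phi_n$ is invariant under unitary conjugation, so $\mathbb E\log\|\Phi_nu\|=\mathbb E\log\|\Phi_n\|+O(\omega)$. It remains to show that $n^{-1}\mathbb E\log\|\Phi_n\|\to-\Lambda_W$.

Let $Z_n$ be the matrix solution of the eigenvalue equation with $Z_0=0$ and $Z_1=I$. Solving the resolvent equation gives
$$\Phi_n^*=(Z_{n+1}-\bar\rho Z_n)^{-1}.$$
The matrix $Z_n^*Z_{n+1}$ is Hermitian and $\Im\rho\ne0$. So, uniformly in $n$, the number $\|\Phi_n\|^{-1}$ is comparable to the least singular value of $T_n\cdots T_1$ restricted to $\mathbb C^W\oplus0$.

By Oseledets' theorem, $-n^{-1}\log\|\Phi_n\|$ converges almost surely to the least Lyapunov exponent of a vector in this $W$-dimensional space. That exponent is at most $\Lambda_W$. It is positive by (4.16) and the Borel–Cantelli lemma, so it equals $\Lambda_W$.

The expectations also converge. Indeed, $|\log\|\Phi_n\||$ is at most a constant plus $\sum_{a\le n}\log\max\{\|T_a\|,\|T_a^{-1}\|\}$, which gives uniform integrability. ∎
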